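\documentclass[10pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\ka{\kappa}
\def\D{{\mathcal D}}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[The log-log lower bound for $L^2$-critical NLS]{The log-log lower
bound for arbitrary blow-up solutions of $L^2$-critical nonlinear
Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every solution of the focusing $L^2$-critical nonlinear
Schr\"odinger equation which blows up at a finite time $T$ satisfies
\[
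\limsup_{t\to T}\frac{(T-t)\|\nabla u(t)\|_{L^2}^2}{\log|\log(T-t)|}\ge c_n>0 .
\]
There is no assumption on the mass, the symmetry or the dimension $n$, and a
quadratic potential of any signature is allowed. In particular, blow-up never
takes place at the self-similar rate. In self-similar variables, the equation
acquires a repulsive harmonic potential. A virial estimate with exponential
weights shows that this potential forces any concentrated solution to lose
mass, whatever its shape.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

This paper concerns the speed of blow-up for the focusing $L^2$-critical
equation
\begin{equation}\label{eq:nls}
i\d_t u+\frac12\Delta u=V(x)u-|u|^{4/n}u\quad ;\quad u\big|_{t=0}=u_0\, ,
\end{equation}
where $x\in\R^n$ and $n\ge1$. We always work in one of two settings:
\begin{itemize}
\item[(a)] $V=0$ and $u_0\in H^1(\R^n)$;
\item[(b)] $V\in C^\infty(\R^n;\R)$ has bounded derivatives of all orders
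$\ge2$, and $u_0$ belongs to $\Sigma=\{f\in H^1(\R^n)\ ;\ |x|f\in L^2(\R^n)\}$.
\end{itemize}
Case (b) includes all real polynomials of degree two. The Cauchy problem is
locally well-posed, in $H^1$ and in $\Sigma$ respectively. With $p=2+4/n$, the
mass and the energy
\begin{equation*}
M=\|u(t)\|_{L^2}^2\quad ;\quad
E=\frac12\|\nabla u(t)\|_{L^2}^2+\int_{\R^n}V|u(t)|^2-\frac2p\|u(t)\|_{L^p}^p
\end{equation*}
are conserved. If the maximal time of existence $T$ is finite, then
$\|\nabla u(t)\|_{L^2}\to\infty$ as $t\to T$, and we say that $u$ blows up at
time $T$. See \cite{Caz,Ca11} for these facts, and \cite{Gl,Ca02} for examples
of blow-up.

Carles \cite{Ca03,Ca05} showed that a quadratic potential with a repulsive
direction works against blow-up: once $u_0$ is fixed, a strong enough repulsion
makes the solution global and asymptotically linear. His results do not cover
large focusing solutions in a repulsive potential of given strength. That
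problem contains a basic question about the equation \emph{without} potential.
Indeed, when $V=0$, a solution which blows up becomes, in self-similar
variables, a global solution of \eqref{eq:nls} with the potential $-|x|^2/2$
which does not scatter. A scattering criterion for the second equation is
thus a lower bound on the blow-up speed for the first.

Let us recall what is known about this speed when $V=0$. The local theory gives
the self-similar lower bound $\|\nabla u(t)\|_{L^2}^2\ge c/(T-t)$, see
\cite{CW}. Fraiman \cite{Fr} and Landman, Papanicolaou, Sulem and Sulem
\cite{LPSS} predicted that stable blow-up is slightly faster, and obeys the
\emph{log-log law}
\begin{equation}\label{eq:loglog}
\|\nabla u(t)\|_{L^2}^2\sim C\,\frac{\log|\log(T-t)|}{T-t}\, \cdot
\end{equation}
Perelman \cite{Pe} constructed such solutions for $n=1$. Merle and Rapha\"el
studied all solutions whose mass is slightly above that of the ground state.
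In this class they ruled out the self-similar rate \cite{MR04}, proved the
log-log lower bound, and obtained \eqref{eq:loglog} for an open set of data
\cite{MR05a,MR06}. Their analysis relies on the closeness of the solution to a
rescaled ground state, and on a spectral property which is proved for $n=1$ and
checked numerically in low dimensions \cite{FMR}.

For large mass no such description of the solution is available. Particular
solutions are known, for instance with several log-log points \cite{Fan}, and
a probabilistic explanation of \eqref{eq:loglog} was proposed by Nawa
\cite{Na}. Self-similar solutions which are compact in $L^2$ up to scaling
were excluded in the study of minimal blow-up solutions \cite{KTV}, but a
general blow-up solution has no such compactness. We are not aware of an earlier
proof that the self-similar rate is impossible for large mass, even for $n=1$.
Our main result is the following.

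\begin{theo}\label{theo:main}
For every $n\ge1$ there is $c_n>0$ with the following property. Let $u$ be a
solution of \eqref{eq:nls} which blows up at a finite time $T$. There is
$L_0>0$ such that for all $0\le t_1<t_2<T$ with
$L:=\log\frac{T-t_1}{T-t_2}\ge L_0$,
\begin{equation}\label{eq:window}
\sup_{t_1\le t\le t_2}(T-t)\|\nabla u(t)\|_{L^2}^2\ge c_n\log L\, .
\end{equation}
In particular,
\begin{equation*}
\limsup_{t\to T}\frac{(T-t)\|\nabla u(t)\|_{L^2}^2}{\log|\log(T-t)|}\ge c_n\, .
\end{equation*}
\end{theo}

\begin{rema}
The constant $c_n$ depends neither on the mass nor on $V$. The solutions
satisfying \eqref{eq:loglog} show that the factor $\log|\log(T-t)|$ cannot be
replaced by one which grows faster.
\end{rema}

Near the ground state mass, Merle and Rapha\"el \cite{MR05b} also proved that
log-log blow-up leaves behind a singular remainder, whereas faster blow-up
leaves a remainder in $H^1$. The first of these phenomena persists for
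arbitrary mass: a remainder with any positive regularity forces a speed larger
than \eqref{eq:loglog}.

\begin{theo}\label{theo:profile}
Let $u$ blow up at a finite time $T$. Suppose that there are a finite set
$Z\subset\R^n$, a number $\alpha>0$ and a function $u^*\in H^\alpha(\R^n)$ such
that, for every $r>0$, $u(t)\to u^*$ in $L^2(\{\dist(x,Z)>r\})$ as $t\to T$.
Then
\begin{equation*}
\limsup_{t\to T}\frac{(T-t)\|\nabla u(t)\|_{L^2}^2}{|\log(T-t)|^\gamma}=\infty\, ,
\quad\text{where }\gamma=\frac1{(n+2)^2}\,\cdot
\end{equation*}
\end{theo}

For the repulsive harmonic potential, we obtain a scattering criterion with no
restriction on the size of the data. We write $U_V(t)=e^{-it(-\Delta/2+V)}$.

\begin{cor}\label{cor:scat}
Let $V(x)=-|x|^2/2$, and let $u\in C([0,\infty);\Sigma)$ solve \eqref{eq:nls}.
Then either $U_V(-t)u(t)$ converges in $\Sigma$ as $t\to+\infty$, or
\begin{equation*}
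\limsup_{t\to+\infty}\frac{\|u(t)\|_{L^p}^p}{\log t}\ge c_n\, .
\end{equation*}
\end{cor}

The picture behind these results is the classical one. In self-similar
variables, with time $s\sim\frac12|\log(T-t)|$, a bump of frequency $\ka$ sits
on top of an inverted parabola. It loses mass by tunnelling, at a rate
$e^{-C\ka^2}$. Since the total mass is finite, $\ka^2$ cannot stay below a
small multiple of $\log s$.

The difficulty is to bound the loss from below without knowing the shape of the
bump. We use a virial identity in a single coordinate, with a weight
$e^{2\ka y_1}$ whose exponent exceeds the frequency of the solution. The key
observation is that, for such a weight, the kinetic term absorbs the focusing
term \emph{whatever the mass} (Lemma~\ref{lem:absorb}). The repulsive force
then lets us level off the weight at a distance $O(\ka)$ from the origin, so
that its total height is only $e^{C\ka^2}$.

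Several ingredients have a history. Exponential weights and convexity were used
by Froese and Herbst \cite{FH} to exclude embedded eigenvalues, and by
Escauriaza, Kenig, Ponce and Vega \cite{EKPV} to exclude concentrating solutions
with fast decay. Weights which level off appear in resolvent estimates, see
\cite{Da}. Rewriting a virial form in terms of a weighted unknown is a device
used in \cite{KMM}, and measuring the radiated mass at an exponentially large
distance is an idea of \cite{MR06}.

Section~\ref{sec:prelim} collects the Strichartz estimates and introduces the
self-similar variables. The virial estimate is established in
Section~\ref{sec:virial}. The three results above are deduced from it in
Section~\ref{sec:proof}, and Section~\ref{sec:discussion} comments on their
scope.

\section{Strichartz estimates and self-similar variables}
\label{sec:prelim}

From now on, $u$ is a solution which blows up at time $T<\infty$. The constants
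denoted by $C$, or implicit in $\lesssim$ and $O(\cdot)$, depend only on $n$.
Those denoted by $C_u$ may also depend on $u$ and $V$.

By Fujiwara's description of the propagator \cite{Fu}, there is $t_V>0$ such
that $\|U_V(t)\|_{L^1\to L^\infty}\le|t|^{-n/2}$ for $0<|t|\le t_V$. Hence
\cite{KT}, if $I$ is an interval of length at most $t_V$, if $t_0\in I$, and if
$i\d_tf+\frac12\Delta f-Vf=F_1+F_2$ on $I$, then
\begin{equation}\label{eq:stri}
\|f\|_{L^\infty(I;L^2)}+\|f\|_{L^p(I\times\R^n)}\lesssim
\|f(t_0)\|_{L^2}+\|F_1\|_{L^1(I;L^2)}+\|F_2\|_{L^{p'}(I\times\R^n)}\, .
\end{equation}
The following facts are standard when $V=0$ (see \cite{CW,MT}).

\begin{lem}\label{lem:basic}
There are $B,M_0>0$ and $T_0\in[0,T)$, with $T-T_0\le t_V$, such that for
$T_0\le t<T$:
\begin{itemize}
\item[(i)] $\int(|V|+|\nabla V|^2)|u(t)|^2\le B$;
\item[(ii)] $\frac12\|\nabla u(t)\|_{L^2}^2\le\|u(t)\|_{L^p}^p\le
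2\|\nabla u(t)\|_{L^2}^2$;
\item[(iii)] there is a cube $Q$ with sides parallel to the axes, of side
length $\sqrt{2(T-t)}$, such that $\int_Q|u(t)|^2\ge M_0$.
\end{itemize}
\end{lem}

\begin{proof}
Point (i) is trivial in case (a). In case (b), the virial identity \cite{Ca11}
gives
\begin{equation*}
\frac{d^2}{dt^2}\|xu\|_{L^2}^2=4E-\int(4V+2x\cdot\nabla V)|u|^2
\le C_u\left(1+\|xu\|_{L^2}^2\right).
\end{equation*}
Thus $\|xu\|_{L^2}$ is bounded on $[0,T)$, and (i) follows. By conservation of
energy, $\|u\|_{L^p}^p/\|\nabla u\|_{L^2}^2$ then tends to
$p/4\in(\frac12,\frac32]$ as $t\to T$, which gives (ii).

Let $G$ be the norm of $\nabla u$ in
$L^\infty([t,t'];L^2)\cap L^p([t,t']\times\R^n)$, with $t<t'<T$. We
differentiate \eqref{eq:nls} and use \eqref{eq:stri}, (i) and (ii), to get
\begin{equation*}
G\lesssim\|\nabla u(t)\|_{L^2}+(T-t)\sqrt B+\left((T-t)G^2\right)^{2/(n+2)}G\, .
\end{equation*}
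For $t$ close to $T$, the second term is smaller than the first. If
$(T-t)\|\nabla u(t)\|_{L^2}^2$ were small enough, a continuity argument would
bound $G$ uniformly in $t'$, which is impossible. Hence
$(T-t)\|\nabla u(t)\|_{L^2}^2\gtrsim1$ for $t$ close to $T$. Now sum the
Gagliardo--Nirenberg inequality over a tiling of $\R^n$ by cubes $Q$ of side
length $\sqrt{2(T-t)}$:
\begin{equation*}
\|u\|_{L^p}^p\lesssim\sup_Q\|u\|_{L^2(Q)}^{4/n}
\left(\|\nabla u\|_{L^2}^2+\frac M{T-t}\right)
\lesssim(1+M)\sup_Q\|u\|_{L^2(Q)}^{4/n}\|\nabla u\|_{L^2}^2\, .
\end{equation*}
Together with (ii), this proves (iii).
\end{proof}

Define the self-similar time $s$, with inverse $t=t(s)$, and the rescaled
frequency $N(s)$ by
\begin{equation*}
\rho=\sqrt{2(T-t)}=e^{-s}\quad ;\quad N(s)=\rho\,\|\nabla u(t)\|_{L^2}\, .
\end{equation*}
Then $dt=\rho^2ds$. Given $a\in\R$, we set, with $e_1=(1,0,\dots,0)$,
\begin{equation}\label{eq:lens}
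v(s,y)=\rho^{n/2}u(t,ae_1+\rho y)\quad ;\quad z(s,y)=e^{i|y|^2/2}v(s,y)\, .
\end{equation}
A direct computation gives
\begin{equation}\label{eq:z}
i\d_sz+\frac12\Delta z=\left(-\frac{|y|^2}2+W\right)z-|z|^{4/n}z\, ,
\quad W(s,y)=\rho^2V(ae_1+\rho y)\, .
\end{equation}
We have $\|z\|_{L^2}^2=M$, $\|\nabla v\|_{L^2}=N(s)$ and
$|\d_1z|\le|\d_1v|+|y_1||z|$. For $t\ge T_0$, Lemma~\ref{lem:basic} yields
\begin{equation}\label{eq:zbounds}
\|z(s)\|_{L^p}^p\le2N(s)^2\quad ;\quad\int|\d_1W||z|^2\le\rho^3\sqrt{BM}\, .
\end{equation}
All the norms in \eqref{eq:stri} are invariant under \eqref{eq:lens}, the
source terms being multiplied by an additional factor $\rho^2$. Therefore
\eqref{eq:stri} also holds for the linear part of \eqref{eq:z}, as long as
$t\ge T_0$.

Next, let $\psi\in W^{4,\infty}(\R)$ have compact support, and regard it as a
function of $y_1$. The function $X(s)=\int\psi|z|^2dy$ is $C^2$, with
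$X'=\int\psi'\IM(\bar z\,\d_1z)\,dy$ and
\begin{equation}\label{eq:virial}
X''=\int\left(\psi''|\d_1z|^2-\frac14\psi''''|z|^2+\psi'\,(y_1-\d_1W)|z|^2
-\frac2{n+2}\,\psi''|z|^p\right)dy\, .
\end{equation}
These identities are the local conservation laws of mass and of the first
component of momentum for $u$, integrated in $x_2,\dots,x_n$ and written in the
variables \eqref{eq:lens}. They involve only $z$ and $\d_1z$ on a bounded range
of $y_1$, so they are valid in case (a) as well.

Finally, mass cannot travel far when $N$ is bounded.

\begin{lem}\label{lem:transport}
If $\chi=\chi(x_1)$ is Lipschitz with values in $[0,1]$, and $s\le s'$, then
\begin{equation*}
\Big|\,\|\chi u(t(s'))\|_{L^2}-\|\chi u(t(s))\|_{L^2}\Big|
\le\|\chi'\|_{L^\infty}\int_s^{s'}N(\tau)e^{-\tau}d\tau\, .
\end{equation*}
\end{lem}

\begin{proof}
We have $\frac d{dt}\|\chi u\|_{L^2}^2=2\int\chi\chi'\IM(\bar u\,\d_1u)$. Apply
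the Cauchy--Schwarz inequality, and note that
$\|\nabla u\|_{L^2}\,dt=N(s)e^{-s}ds$.
\end{proof}

\section{A virial estimate with exponential weights}
\label{sec:virial}

Let $\ka$ be a large integer. We set
\begin{equation*}
m=n(n+2)\quad ;\quad A=e^{250\ka^2}\quad ;\quad
\mu(s,r)=\int_{r\le|y_1|\le3A}|z(s,y)|^2dy\, .
\end{equation*}
The next proposition says that if almost no mass is found at distance $A$ for
some time, then almost no mass is found anywhere within this distance.

\begin{prop}\label{prop:key}
There is $\eps\in(0,\frac12]$, depending only on $n$, such that the following
holds for all $\ka$ larger than a constant depending on $u$ and $V$. Let
$a,s_*\in\R$. Suppose that, whenever $|s-s_*|\le\ka^{m+3}$,
\begin{gather}
e^{-s}\le1/A\quad ;\quad N(s)\le\eps\ka\, ,\label{eq:H1}\\
\mu(s,r)\le4\ka^2/r^2\quad\text{for }1\le r\le A\, .\label{eq:H2}
\end{gather}
Then
\begin{equation*}
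\int_{|y_1|\le A}|z(s_*,y)|^2dy\le e^{-\ka^2/2}\, .
\end{equation*}
\end{prop}

For the rest of this section we assume \eqref{eq:H1} and \eqref{eq:H2}, all
times satisfy $|s-s_*|\le\ka^{m+3}$, and $\ka$ is as large as needed. In
particular $t(s)\ge T_0$. The value of $\eps$ is fixed in
Lemma~\ref{lem:absorb}.

Let $R$ be an integer with $100\ka\le R\le\ka^{m+1}$. Define a positive
function $g\in C^1(\R)$ by $g(0)=1$ and
\begin{equation*}
(\log g)'(y_1)=
\begin{cases}
\ka&\text{if }y_1\le R\, ,\\
\ka-(y_1-R)&\text{if }R\le y_1\le R+2\ka\, ,\\
-\ka&\text{if }y_1\ge R+2\ka\, .
\end{cases}
\end{equation*}
Thus $g=e^{\ka y_1}$ for $y_1\le R$. The maximum of $g$ is $e^{\ka R+\ka^2/2}$,
and
\begin{equation}\label{eq:g}
1\le\Theta:=\int_\R g^2\le e^{2\ka R+2\ka^2}\quad ;\quad
g(y_1)\le e^{-\ka|y_1|/2}\quad\text{for }|y_1|\ge A/2\, .
\end{equation}
Put $g_\pm(y_1)=g(\pm y_1)$, and let $\psi$ be the even convex function such
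that
\begin{equation*}
\psi''=g_+^2+g_-^2\quad ;\quad\psi(0)=\psi'(0)=0\, .
\end{equation*}
Then $|\psi'|\le\Theta$, $0\le\psi\le y_1\psi'$, and
\begin{equation}\label{eq:psi}
\psi(y_1)=\frac{\cosh(2\ka y_1)-1}{2\ka^2}\quad\text{for }|y_1|\le R\, .
\end{equation}
For $y_1\ge R-1$ we have
$\psi'(y_1)\ge\int_{y_1-1/\ka}^{y_1}g^2\ge e^{-2}g(y_1)^2/\ka$. Since
$R-1\ge99\ka$, this gives
\begin{equation}\label{eq:force}
y_1\psi'(y_1)\ge3\,g(y_1)^2\quad\text{for }y_1\ge R-1\, .
\end{equation}
Fix $\chi_0\in C_0^\infty((-2,2);[0,1])$, equal to $1$ on $[-1,1]$. We set
$\psi_A=\chi_0(y_1/A)\psi$ and
\begin{equation*}
X(s)=\int\psi_A|z|^2\quad ;\quad
\D_\pm(s)=\int|\d_1(g_\pm z)|^2+\int_{R-1\le\pm y_1\le A}g_\pm^2|z|^2\, .
\end{equation*}
Note that $\D_\pm$ is finite, because $g$ decays exponentially at both ends.

\begin{lem}\label{lem:convex}
We have
\begin{equation*}
X''\ge\frac12X+\sum_\pm\left(\D_\pm-\int g_\pm^2|z|^p\right)
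-C\,\frac{\Theta\ka^2}A\, \cdot
\end{equation*}
\end{lem}

\begin{proof}
We use \eqref{eq:virial} with the weight $\psi_A$, and first remove the cutoff.
By \eqref{eq:g}, and since $|\psi'''|+|\psi''''|\lesssim\ka^2\psi''$,
\begin{equation*}
|\psi_A''-\psi''|+|\psi_A''''-\psi''''|\lesssim
\frac\Theta A{\bf1}_{A\le|y_1|\le2A}+\ka^2e^{-\ka|y_1|}{\bf1}_{|y_1|\ge A}\, .
\end{equation*}
From \eqref{eq:zbounds}, \eqref{eq:H1} and \eqref{eq:H2} we have
$\|\nabla v\|_{L^2}^2+\|z\|_{L^p}^p\le\ka^2$ and $A^2\mu(s,A)\le4\ka^2$. As
$|\d_1z|\le|\d_1v|+|y_1||z|$, replacing $\psi_A''$ and $\psi_A''''$ by $\psi''$
and $\psi''''$ therefore costs $O(\Theta\ka^2/A)$.

The region $|y_1|\ge A$ contributes $O(A\Theta\mu(s,A))=O(\Theta\ka^2/A)$ to
$X$ and to $\int y_1\psi_A'|z|^2$. The term containing $W$ is
$O(\Theta A^{-3}\sqrt{BM})$, by \eqref{eq:zbounds} and \eqref{eq:H1}, so it
obeys the same bound.

An integration by parts gives
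\begin{equation*}
\int g_\pm^2|\d_1z|^2-\frac14(g_\pm^2)''|z|^2
=\int|\d_1(g_\pm z)|^2+\frac12(\log g_\pm)''g_\pm^2|z|^2\, .
\end{equation*}
Here $(\log g_\pm)''$ equals $-1$ for $R<\pm y_1<R+2\ka$, and vanishes
elsewhere. Finally, $y_1\psi'\ge\psi$ and \eqref{eq:force} yield
\begin{equation*}
\int_{|y_1|\le A}y_1\psi'|z|^2\ge\frac12\int_{|y_1|\le A}\psi|z|^2
+\frac32\sum_\pm\int_{R-1\le\pm y_1\le A}g_\pm^2|z|^2\, .
\end{equation*}
The lemma follows by collecting these terms, since $2/(n+2)\le1$.
\end{proof}

We now absorb the nonlinear term. The quantities $\D_\pm$ control only one
derivative, in the direction $y_1$. Strichartz estimates make up for the other
directions, at the price of an average over a short time.

\begin{lem}\label{lem:absorb}
There is $\eps\in(0,\frac12]$, depending only on $n$, for which the following
holds. If $I$ is an interval of length $\ka^{-2}$ on which
$\mu(s,R-2)\le\ka^{-m}$, then
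\begin{equation*}
\int_I\int g_\pm^2|z|^p\,dy\,ds\le\frac12\int_I\D_\pm\,ds+\frac{|I|}A\, \cdot
\end{equation*}
\end{lem}

\begin{proof}
By symmetry we consider only the sign $+$. For $j\in\Z$, introduce the slabs
\begin{equation*}
\Omega_j=I\times\{j\le\ka y_1\le j+1\}\quad ;\quad
\Omega_j^*=I\times\{j-1\le\ka y_1\le j+2\}\, .
\end{equation*}
On $\Omega_j^*$, the weight $g$ is within a factor $e^2$ of $g_j:=g(j/\ka)$.
Put $w=gz$ and
\begin{equation*}
P_j=\|z\|_{L^p(\Omega_j)}\quad ;\quad b_j=\ka\|w\|_{L^2(\Omega_j^*)}
\quad ;\quad D=\|\d_1w\|_{L^2(I\times\R^n)}^2\, .
\end{equation*}
We have to estimate $\sum_jg_j^2P_j^p$. If $D=0$ then $w=0$, so we assume
$D>0$. By \eqref{eq:zbounds} and \eqref{eq:H1},
\begin{equation}\label{eq:small}
\sum_jP_j^p=\|z\|_{L^p(I\times\R^n)}^p\le2\eps^2\quad ;\quad
\|\nabla v\|_{L^2(I\times\R^n)}\le\eps\, .
\end{equation}

\smallskip
\noindent\emph{Step 1: a local Strichartz estimate.}
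Let $\chi=\chi(y_1)$ be equal to $1$ on $\Omega_j$ and to $0$ outside
$\Omega_j^*$, with $|\chi^{(k)}|\lesssim\ka^k$ for $k\le2$. The function
$\chi z$ solves the linear part of \eqref{eq:z}, with source terms
\begin{equation*}
F_1=\chi'\d_1z+\frac12\chi''z\quad ;\quad F_2=-|z|^{4/n}\chi z\, .
\end{equation*}
We apply \eqref{eq:stri} from a time in $I$ at which $\|\chi z\|_{L^2}$ is
minimal. This minimum is $\lesssim\ka\|z\|_{L^2(\Omega_j^*)}$. Moreover,
\begin{align*}
\|F_1\|_{L^1(I;L^2)}&\lesssim\|\d_1z\|_{L^2(\Omega_j^*)}
+\ka\|z\|_{L^2(\Omega_j^*)}\, ,\\
\|F_2\|_{L^{p'}(I\times\R^n)}&\le(2\eps^2)^{2/(n+2)}
\|\chi z\|_{L^p(I\times\R^n)}\, .
\end{align*}
For $\eps$ small, the last term is absorbed by the left hand side of
\eqref{eq:stri}. Since $g\,|\d_1z|\le|\d_1w|+\ka|w|$, we obtain
\begin{equation}\label{eq:local}
g_jP_j\lesssim b_j+\|\d_1w\|_{L^2(\Omega_j^*)}\quad\text{for all }j\in\Z\, .
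\end{equation}

\smallskip
\noindent\emph{Step 2: the indices $j\le\ka R-2$.}
For these indices $g=e^{\ka y_1}$ on $\Omega_j^*$, and $g_j=e^j$.
Differentiating $|w|=e^{\ka y_1}|v|$, we find
$\ka|w|\le|\d_1w|+e^{\ka y_1}|\d_1v|$ almost everywhere on $\Omega_j^*$. By
\eqref{eq:small}, this gives the first of the two estimates
\begin{equation}\label{eq:b}
b_j\lesssim\sqrt D+e^j\quad ;\quad|b_{j+1}-b_j|\le\sqrt D\, .
\end{equation}
The second holds because
$\ka\|w(\cdot+e_1/\ka)-w\|_{L^2(I\times\R^n)}\le\sqrt D$.

Define $j_0\in\Z$ by $e^{j_0}\le\sqrt D<e^{j_0+1}$. The indices $j\le j_0$ in
our range contribute at most $D\sum P_j^p\le2\eps^2D$.

Consider now $j=j_0+k\le\ka R-2$, with $k\ge1$. The first estimate in
\eqref{eq:b} gives $b_{j_0}\lesssim\sqrt D$, and the second then gives
$b_j\lesssim k\sqrt D$. Hence, by \eqref{eq:local},
\begin{equation*}
e^jP_j\lesssim k\sqrt D\, ,\quad\text{and therefore}\quad P_j\lesssim ke^{-k}\, .
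\end{equation*}
We also have $P_j^{2/n}\lesssim\eps^{2/(n+2)}$, by \eqref{eq:small}. Thus
\begin{equation*}
e^{2j}P_j^p=(e^jP_j)^2\,P_j^{2/n}\,P_j^{2/n}
\lesssim D\,k^2\,(ke^{-k})^{2/n}\,\eps^{2/(n+2)}\, ,
\end{equation*}
which is summable in $k$. Altogether,
\begin{equation}\label{eq:inner}
\sum_{j\le\ka R-2}g_j^2P_j^p\lesssim\eps^{2/(n+2)}D\, .
\end{equation}

\smallskip
\noindent\emph{Step 3: the indices $\ka R-1\le j\le\ka A/2$.}
Now $R-1\le y_1\le A$ on $\Omega_j^*$. Let $\chi=\chi(y_1)\in[0,1]$ be equal to
$1$ on $[R-1,A]$ and to $0$ outside $[R-2,3A]$, with $|\chi'|\le1$. For
$s\in I$, the Gagliardo--Nirenberg inequality and the assumption on $\mu$ give
\begin{equation*}
\|\chi v\|_{L^p}^p\lesssim\|\chi v\|_{L^2}^{4/n}\|\nabla(\chi v)\|_{L^2}^2
\lesssim\ka^{-2m/n}\ka^2\, .
\end{equation*}
Hence $P_j^p\lesssim\ka^{-2(n+2)}$, that is, $P_j^{4/n}\lesssim\ka^{-4}$. By
\eqref{eq:local} and the bounded overlap of the slabs $\Omega_j^*$,
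\begin{equation}\label{eq:outer}
\sum_{\ka R-1\le j\le\ka A/2}g_j^2P_j^p\lesssim
\ka^{-4}\left(\ka^2\int_I\int_{R-1\le y_1\le A}|w|^2+D\right)
\lesssim\ka^{-2}\int_I\D_+\,ds\, .
\end{equation}

The remaining slabs lie in $\{y_1\ge A/2\}$. By \eqref{eq:g} and
\eqref{eq:small}, this region contributes at most $e^{-\ka A/2}\le|I|/A$ to the
integral we are estimating. In view of \eqref{eq:inner} and \eqref{eq:outer},
the lemma follows by taking $\eps$ small in terms of $n$, and $\ka$ large.
\end{proof}

\begin{lem}\label{lem:step}
Suppose that $|s_0-s_*|\le\ka^{m+3}-\ka^3$, and that $\mu(s,R-2)\le\ka^{-m}$
whenever $|s-s_0|\le\ka^3$. Then
\begin{equation*}
\int_{|y_1|\le A}\psi\,|z(s_0)|^2\le\frac{e^{2\ka R+3\ka^2}}A\, \cdot
\end{equation*}
\end{lem}

\begin{proof}
Let $J=[s_0-\ka^3,s_0+\ka^3]$ and $\beta(s)=e^{-|s-s_0|/2}$. Split $J$ into
intervals of length $\ka^{-2}$. On each of them $\sup\beta\le2\inf\beta$, so
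Lemmas~\ref{lem:convex} and \ref{lem:absorb} give
\begin{equation*}
\int_J\beta X''\ge\frac12\int_J\beta X-C\,\frac{\Theta\ka^2}A\, \cdot
\end{equation*}
On the other hand, $\beta''=\frac14\beta-\delta_{s_0}$ and
$|X|+|X'|\le C_u\Theta A$. Integrating by parts, we get
\begin{equation*}
\int_J\beta X''\le\frac14\int_J\beta X-X(s_0)+C_u\Theta Ae^{-\ka^3/2}\, .
\end{equation*}
Since $X\ge0$, and $C_uA^2e^{-\ka^3/2}\le1$ for $\ka$ large, we infer
$X(s_0)\lesssim\Theta\ka^2/A$. We conclude with \eqref{eq:g}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We move the weight inward by steps of length $\ka$. For an integer $k$ with
$100\le k\le\ka^m$, consider the statement
\begin{equation*}
({\mathcal P}_k)\qquad\mu(s,k\ka-2)\le\ka^{-m}\quad\text{whenever }
|s-s_*|\le k\ka^3\, .
\end{equation*}
For $k=\ka^m$, it follows from \eqref{eq:H2}.

Assume $({\mathcal P}_k)$ for some $k>100$, and let
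$|s_0-s_*|\le(k-1)\ka^3$. Lemma~\ref{lem:step} applies with $R=k\ka$. Put
$r=R-\ka-2$. By \eqref{eq:psi} and monotonicity, we have
$\psi\ge e^{2\ka r}/(8\ka^2)$ for $|y_1|\ge r$. Therefore
\begin{equation*}
\mu(s_0,r)\le\frac{8\ka^2e^{5\ka^2+4\ka}}A+\mu(s_0,A)\le\ka^{-m}\, ,
\end{equation*}
which is $({\mathcal P}_{k-1})$. By induction, $({\mathcal P}_{100})$ holds.

We apply Lemma~\ref{lem:step} once more, with $R=100\ka$ and $s_0=s_*$:
\begin{equation*}
\int_{|y_1|\le A}\psi\,|z(s_*)|^2\le e^{-47\ka^2}\, .
\end{equation*}
Let $\eta=e^{-\ka^2}$. By \eqref{eq:psi}, $\psi\ge\eta^2$ for $|y_1|\ge\eta$.
Moreover, for every $y_1$,
\begin{equation*}
\int_{\R^{n-1}}|z|^2dy_2\dots dy_n\le2\|v\|_{L^2}\|\d_1v\|_{L^2}\le\ka\sqrt M\, .
\end{equation*}
The mass of $z(s_*)$ in $\{|y_1|\le A\}$ is thus at most
$e^{-45\ka^2}+2\eta\ka\sqrt M$, which is less than $e^{-\ka^2/2}$ for $\ka$
large.
\end{proof}

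\section{Proof of Theorems~\ref{theo:main} and \ref{theo:profile}}
\label{sec:proof}

We keep the notation $\eps$, $m$, $A$ of the previous section. Our first step
is to restate Proposition~\ref{prop:key} in terms of the solution at a single
later time.

\begin{lem}\label{lem:late}
Let $\ka$ be large in terms of $u$ and $V$, let $a,s_*\in\R$, and let
$s'\ge s_*+\ka^{m+3}$. Suppose that, whenever $|s-s_*|\le\ka^{m+3}$, we have
\eqref{eq:H1} and
\begin{gather}
\int_s^{s'}N(\tau)e^{-\tau}d\tau\le\eps\ka e^{-s}\, ,\label{eq:H3}\\
\|u(t(s'))\|_{L^2(\frac12e^{-s}\le|x_1-a|\le4Ae^{-s})}\le1/A\, .\label{eq:H4}
\end{gather}
Then $\|u(t(s'))\|_{L^2(|x_1-a|\le e^{-s_*})}\le e^{-\ka^2/5}$.
\end{lem}

\begin{proof}
Let $|s-s_*|\le\ka^{m+3}$, $\rho=e^{-s}$ and $1\le r\le A$. Choose $\chi$ equal
to $1$ for $r\rho\le|x_1-a|\le3A\rho$, equal to $0$ for $|x_1-a|\le r\rho/2$
and for $|x_1-a|\ge4A\rho$, with $|\chi'|\le2/(r\rho)$. By
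Lemma~\ref{lem:transport}, \eqref{eq:H3} and \eqref{eq:H4},
\begin{equation*}
\mu(s,r)^{1/2}\le\frac1A+\frac{2\eps\ka}r\le\frac{2\ka}r\, \cdot
\end{equation*}
So \eqref{eq:H2} holds, and Proposition~\ref{prop:key} applies.

Now let $\rho=e^{-s_*}$, and choose $\chi$ equal to $1$ for
$|x_1-a|\le A\rho/2$ and to $0$ for $|x_1-a|\ge A\rho$, with
$|\chi'|\le2/(A\rho)$. Lemma~\ref{lem:transport} gives
$\|\chi u(t(s'))\|_{L^2}\le e^{-\ka^2/4}+\ka/A\le e^{-\ka^2/5}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:main}]
We claim that, for $\ka$ large in terms of $u$ and $V$, the inequality
$N\le\eps\ka$ cannot hold throughout an interval $[s_1,s_2]$ with
$t(s_1)\ge0$ and $s_2-s_1=A^4$.

Suppose that it does. For $\ka$ large we have $t(s_2)\ge T_0$. Let $a$ be the
first coordinate of the center of the cube given by
Lemma~\ref{lem:basic}~(iii) at time $t(s_2)$. Then
\begin{equation}\label{eq:conc}
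\int_{|x_1-a|\le e^{-s_2}}|u(t(s_2))|^2\ge M_0\, .
\end{equation}
For integers $1\le k\le A^3/6$, put $\sigma_k=s_1+5Ak$. The sets
\begin{equation*}
E_k=\left\{e^{-\sigma_k-2A}\le|x_1-a|\le e^{-\sigma_k+2A}\right\}
\end{equation*}
are disjoint, and there are more than $MA^2$ of them. Hence
$\|u(t(s_2))\|_{L^2(E_k)}\le1/A$ for some $k$.

Take $s_*=\sigma_k$ and $s'=s_2$. If $|s-s_*|\le\ka^{m+3}$, then
$|s-s_*|\le A$, so $s_1+4A\le s\le s_2$. This gives \eqref{eq:H1} and
\eqref{eq:H3}. The set appearing in \eqref{eq:H4} is contained in $E_k$, so
\eqref{eq:H4} holds too. Lemma~\ref{lem:late} and \eqref{eq:conc} now yield
$M_0\le e^{-2\ka^2/5}$, which is false for $\ka$ large. The claim is proved.

The interval $[t_1,t_2]$ of the theorem has length $L/2$ in the variable $s$.
Apply the claim with the largest integer $\ka$ such that
$A^4=e^{1000\ka^2}\le L/2$. Since $N^2=2(T-t)\|\nabla u\|_{L^2}^2$, we obtain
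\eqref{eq:window} for $L$ large, with $c_n=\eps^2/4000$. The last assertion of
the theorem follows by taking $t_1\to T$ and $T-t_2=(T-t_1)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:profile}]
We may assume $\alpha<\frac12$. Suppose that the conclusion fails. Then
$N(s)\le C_us^{\gamma/2}$ for $s$ large.

Away from $Z$ the solution converges strongly in $L^2$, so the cubes of
Lemma~\ref{lem:basic}~(iii) must approach $Z$ as $t\to T$. Along some sequence
$s_k'\to\infty$, they converge to a point of $Z$. Let $a$ be its first
coordinate. For every $r>0$,
\begin{equation}\label{eq:atom}
\liminf_{k\to\infty}\int_{|x_1-a|\le r}|u(t(s_k'))|^2\ge M_0\, .
\end{equation}

Let $s_*$ be large, and let $\ka=\lceil C_1s_*^{\gamma/2}\rceil$. We choose
$C_1$, independently of $s_*$, so that for $|s-s_*|\le s_*/2$,
\begin{equation*}
N(s)\le\eps\ka\quad ;\quad
\int_s^\infty N(\tau)e^{-\tau}d\tau\le\eps\ka e^{-s}\, .
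\end{equation*}
Since $(m+3)\gamma\le1$ and $\gamma<1$, we have $\ka^{m+3}=o(s_*)$ and
$\log A=o(s_*)$ as $s_*\to\infty$. Thus \eqref{eq:H1} and \eqref{eq:H3} hold
for $s_*$ large.

The sets appearing in \eqref{eq:H4} are all contained in
\begin{equation*}
F=\left\{e^{-2s_*}\le|x_1-a|\le e^{-s_*/4}\right\},
\end{equation*}
which is at a positive distance from $Z$ when $s_*$ is large. Hardy's
inequality in the variable $x_1$ gives
$\|u^*\|_{L^2(F)}\le C_ue^{-\alpha s_*/4}\le1/(2A)$. With $s_*$ fixed,
\eqref{eq:H4} therefore holds for $s'=s_k'$ and all large $k$. By
Lemma~\ref{lem:late} and \eqref{eq:atom}, $M_0\le e^{-2\ka^2/5}$. This is a
contradiction for $s_*$ large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:scat}]
Denote the given solution by $z(s,y)$. Inverting \eqref{eq:lens} with
$T=\frac12$ and $a=0$, we obtain a solution
$\tilde u\in C([0,\frac12);\Sigma)$ of \eqref{eq:nls} without potential. The
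same change of variables relates the two linear flows, so
\begin{equation*}
U_V(-s)z(s)=e^{i|y|^2/2}\,U_0(-t(s))\tilde u(t(s))\, .
\end{equation*}
If $\tilde u$ extends beyond the time $\frac12$, the right hand side converges
in $\Sigma$ as $s\to\infty$. Otherwise $\tilde u$ blows up at $T=\frac12$. By
Lemma~\ref{lem:basic}~(ii), we then have
$\|z(s)\|_{L^p}^p\ge(T-t)\|\nabla\tilde u(t)\|_{L^2}^2$ for $s$ large. Since
$\log|\log(T-t)|\sim\log s$, Theorem~\ref{theo:main} gives the second
alternative.
\end{proof}

\section{Discussion}
\label{sec:discussion}

Theorem~\ref{theo:main} bounds a supremum over a range of scales. It does not
give the log-log lower bound at \emph{every} time close to $T$, as \cite{MR06}
does near the ground state mass. Our argument needs an upper bound on $N$ over
a whole interval of self-similar time, and we do not know whether a solution of
large mass can come back to the self-similar scale infinitely often. What
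\eqref{eq:window} shows is that such visits are short: $N$ cannot stay below a
large value $\Lambda$ for a self-similar time longer than $e^{C\Lambda^2}$.

The constant $c_n$ given by the proof is far from the one in
\eqref{eq:loglog}. It is natural to ask whether the ground state gives the best
constant for all masses. This cannot be seen from Lemma~\ref{lem:absorb}, which
ignores the shape of the solution. We do not expect the exponent $\gamma$ of
Theorem~\ref{theo:profile} to be sharp either. Near the ground state mass,
blow-up which is not of log-log type satisfies
$\|\nabla u(t)\|_{L^2}\ge c/(T-t)$, see \cite{Ra}.

The criticality of the power is essential. It is the reason why the change of
variables \eqref{eq:lens} preserves both the mass and the coefficient of the
nonlinearity, so that every scale takes a comparable share of a finite mass.
For $L^2$-supercritical powers, these shares decrease geometrically, and
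self-similar blow-up does occur \cite{MRS}. On the other hand, the signature of
$V$ plays no role: in the variables \eqref{eq:lens}, the force exerted by $V$
is of size $e^{-3s}$, and the repulsion we exploit is created by the blow-up
itself.

\end{document}
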